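\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{{\bf Modular forms with polynomially large coefficient fields via discriminants}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

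\section{Introduction}

The aim of this paper is to show that, in odd weight and for a fixed nebentypus, nearly every newform of square-free level $N$ has a coefficient field of degree at least a fixed power of $N$. If $f=\sum a_n(f)q^n$ is a normalized cuspidal newform, we write $\Q_f$ for the field generated by its coefficients and $d(f)=[\Q_f:\Q]$.

When a high power of a prime divides the level, $d(f)$ is large because $\Q_f$ contains a large real cyclotomic field (cf.\ \cite{Sa}, \cite{Br}). A nebentypus of large order has a similar effect. At square-free level and with a fixed nebentypus these reasons disappear. Generalizations of Maeda's conjecture still predict degrees as large as $N^{1-\varepsilon}$ (cf.\ \cite{Ts}, \cite{BPR}), but the known bounds are much smaller.

For trivial nebentypus, Serre \cite{Se} obtained growth of the degree from the equidistribution of Hecke eigenvalues. This was made effective in \cite{Ro} and \cite{MS}, and Bettin, Perret-Gentil and Radziwi\l\l{} \cite{BPR} found a form with $d(f)\gg\log\log N$ at every large level not divisible by a fixed prime. Dieulefait, Jim\'enez-Urroz and Ribet \cite{DJR} used congruences to produce large fields in weight $2$ at levels with a prescribed number of prime factors. Their arguments give at best a constant times $\log N$, a bound that Billerey and Menares \cite{BM} reached on a set of primes of lower density at least $3/4$. Lipnowski and Schaeffer \cite{LS} obtained a power of $N$, but only under conjectures on class numbers and primitive roots. In odd weight and for a fixed nebentypus, Theorem 3 of \cite{BPR} gives $d(f)\gg 2^{\omega(N)}$. This is $N^{o(1)}$, and it stays bounded if the number $\omega(N)$ of prime factors does.

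A companion problem is to count the newforms of a given degree. Serre proposed that their number is at most a power, smaller than $1$, of the dimension of the space. In weight $2$ and prime level, Sarnak and Zubrilina \cite{SZ} saved a factor $\exp(c(\log N)^\beta)$ for forms of degree $d$, for any $\beta<2/(d+2)$.

We fix an integer $M\ge1$. The letter $Q$ will always denote a square-free integer greater than $1$ and prime to $M$, and $p,\ell$ will denote primes. Implied constants may depend on $M$ and on the weights involved. Our main result counts the forms of small degree in all the levels $MQ$ at once.

\begin{thm}\label{odd}
Let $k\ge3$ be odd, and let $x\ge3$ and $D\ge1$. Consider the newforms of weight $k$ whose level is $MQ$ for some $Q\le x$ and whose nebentypus has conductor dividing $M$. The number of them with $[\Q_f:\Q]\le D$ is
$$\ll (D\log x)^{53k}.$$
\end{thm}

For fixed $D$ this proves the odd weight analogue of Serre's conjecture for these levels, with a power of the logarithm in place of a power of the dimension. If $\chi$ is an odd primitive character of conductor $M$, there are $\asymp\varphi(Q)$ newforms of weight $k$, level $MQ$ and nebentypus $\chi$ when $Q$ is large (cf.\ \cite{Se}, Section 5). The uniformity in $D$ shows that almost all of them have polynomially large degree.

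\begin{cor}\label{power}
Let $k\ge3$ be odd and let $\chi$ be an odd primitive character of conductor $M$. Consider, for newforms of weight $k$, level $MQ$ and nebentypus $\chi$, the inequality
$$[\Q_f:\Q]>Q^{1/(100k)}.$$
\begin{itemize}
\item[(a)] For every $Q$, it holds for all but $O(Q^{3/5})$ of these newforms.
\item[(b)] For all but $O(x^{3/5})$ of the integers $Q\le x$, it holds for {\bf every} such newform.
\end{itemize}
\end{cor}

For example, for almost all primes $p$, every newform of weight $3$, level $3p$ and nebentypus $\left(\frac{-3}{\cdot}\right)$ has degree greater than $p^{1/300}$. To our knowledge, these are the first unconditional bounds of the size of a power of the level, for square-free levels and a fixed nebentypus. We have not optimized the exponent. Under the Generalized Riemann Hypothesis there are no exceptions for large $Q$, and any exponent below $1/(4k-2)$ is admissible (see the end of Section 6).

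The proof compares two bounds for the discriminant of $\Q_f$. At a prime $p\mid Q$ one has $a_p(f)^2=\chi(p)p^{k-2}$. Choie and Kohnen \cite{CK}, and then the authors of \cite{BPR}, used square roots of this kind to produce multiquadratic extensions. We use them instead as a source of ramification: they force the root discriminant of $\Q_f$ to be at least $\sqrt Q$. On the other hand, a field of small degree that is spanned by coefficients $a_\ell(f)$ with $\ell$ small has small root discriminant.

So we have to show that such coefficients do span $\Q_f$. For $f$ of weight $k$, put $\lambda_f(n)=a_n(f)n^{-(k-1)/2}$. We call a finite set $S$ of newforms {\it independent up to $Y$} if the vectors $(\lambda_f(\ell))_{\ell\le Y}$, for $f\in S$, are linearly independent over $\C$. Fix $K\ge2$, and let $\cF(x)$ be the set of newforms of weight between $2$ and $K$, of level $MQ$ for some $Q\le x$, and with nebentypus of conductor dividing $M$. This set is stable under Galois conjugation, and $|\cF(x)|\ll x^2$.

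\begin{thm}\label{indep}
Let $x$ be sufficiently large in terms of $K$ and $M$, and let $D\ge1$ and $r\ge20$ be integers. There is a set $\cE\subset\cF(x)$ with
$$|\cE|\le (D\log x)^{2r}$$
such that any set of at most $D$ forms in $\cF(x)\setminus\cE$, all of the same level, is independent up to $2x^{13/r}$.
\end{thm}

The method behind this theorem is Linnik's, in the form developed for automorphic representations by Duke and Kowalski \cite{DK}, who counted the forms that share their first eigenvalues with a given one. We apply it to the tensor products of Ramakrishnan \cite{Ra}, because we need to bound the total number of correlated {\it pairs} of forms.

For trivial nebentypus the weight is even and the forced ramification is absent. We do not obtain a power of the level in that case, and we obtain nothing new about the degrees in weight $2$ taken alone. However, Theorem \ref{indep} can be combined with congruences modulo the level, and this gives our second result on coefficient fields.

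\begin{thm}\label{even}
Let $K\ge4$ be even. As the prime $p$ tends to infinity, at most $(K/24+o(1))p$ newforms of level $p$, trivial nebentypus and weight at most $K$ satisfy
$$[\Q_f:\Q]\le\frac{\log p}{250K\log\log p}.$$
\end{thm}

There are $(K-1)p/12+O(1)$ newforms in weight $K$ alone, and $K^2p/48+O(1)$ in the weights up to $K$. So at every large prime level the degree exceeds this bound for a proportion at least $(K-2)/(2K-2)-o(1)$ of the former, and at least $1-2/K-o(1)$ of the latter. This should be compared with the bound $\log\log p$ of \cite{BPR}, which concerns a single form.

Sections 2 to 4 deduce the results on coefficient fields from Theorem \ref{indep}, which is proved in Sections 5 and 6.

\section{The discriminant of the coefficient field: two opposite bounds}

We will use two standard facts. The forms $f^\sigma$, for $\sigma:\Q_f\to\C$, are $d(f)$ distinct newforms with the same weight and level as $f$. Also, $|\lambda_f(\ell)|\le2$ for every prime $\ell$ (cf.\ \cite{De}, and \cite{Li} for the primes dividing the level).

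\begin{lem}\label{lower}
Let $f\in\cF(x)$ have odd weight $k$ and level $MQ$. Then
$$|\disc\Q_f|\ge Q^{d(f)/2}.$$
\end{lem}

\pf Let $\chi$ be the nebentypus, viewed as a character modulo $M$, and let $p\mid Q$. By Theorem 3 of \cite{Li} we have $a_p(f)^2=\chi(p)p^{k-2}$. Let $\mathfrak p$ be a prime of $\Q_f$ above $p$, with ramification index $e_{\mathfrak p}$ and residue degree $f_{\mathfrak p}$. Since $\chi(p)$ is a root of unity,
$$2v_{\mathfrak p}(a_p(f))=(k-2)e_{\mathfrak p}.$$
As $k$ is odd, $e_{\mathfrak p}$ is even. The different is divisible by $\mathfrak p^{e_{\mathfrak p}-1}$, and so
$$v_p(\disc\Q_f)\ge\sum_{\mathfrak p\mid p}f_{\mathfrak p}(e_{\mathfrak p}-1)\ge\frac12\sum_{\mathfrak p\mid p}f_{\mathfrak p}e_{\mathfrak p}=\frac{d(f)}2 .$$
We conclude by taking the product over $p\mid Q$.\epf

We state the upper bound in a form that will also serve in Section 4. If $f$ has weight $k\le K$ with $k\equiv K\pmod2$, we put
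\begin{equation}\label{b}
b_\ell(f)=\ell^{(K-k)/2}a_\ell(f)=\ell^{(K-1)/2}\lambda_f(\ell).
\end{equation}
This is an algebraic integer, and $b_\ell(f^\sigma)=b_\ell(f)^\sigma$.

\begin{lem}\label{upper}
Let $S$ be a Galois stable set of $m$ newforms, with weights at most $K$ and of the same parity as $K$. If $S$ is independent up to $Y$, there are primes $\ell_1,\dots,\ell_m\le Y$ such that $\Delta=\det(b_{\ell_j}(f))_{f\in S,\,j\le m}$ satisfies
$$\Delta^2\in\Z,\qquad 0<|\Delta|^2\le(4mY^{K-1})^m.$$
\end{lem}

\pf By (\ref{b}) the matrix $(b_\ell(f))_{f\in S,\,\ell\le Y}$ has rank $m$, so it has a non-zero minor $\Delta$ of size $m$. Galois conjugation permutes the rows, so the algebraic integer $\Delta^2$ is rational. Each entry has absolute value at most $2Y^{(K-1)/2}$, and the bound is Hadamard's inequality.\epf

\begin{prop}\label{key}
Let $f\in\cF(x)$ have odd weight $k$ and level $MQ$. If the Galois orbit of $f$ is independent up to $Y$, then
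$$Q^{1/2}\le 4\,d(f)\,Y^{k-1}.$$
\end{prop}

\pf Apply Lemma \ref{upper} to the orbit, with $K=k$ and $m=d(f)$. Then $\Delta^2$ is the discriminant of a basis of $\Q_f$ made of algebraic integers, namely the $a_{\ell_j}(f)$. Hence it is a non-zero multiple of $\disc\Q_f$. Now use Lemma \ref{lower} and take $m$-th roots.\epf

\section{The proof of Theorem \ref{odd} and of its corollary}

We may assume that $D$ is an integer. We take $K=k$, and first count the forms of weight $k$ with $d(f)\le D$ and $y/2<Q\le y$, where $y\le x$. For bounded $y$ there are $O(1)$ of them. If $D\ge y^{1/(25k)}$, their number is at most $|\cF(y)|\ll y^2\le D^{50k}$.

Suppose then that $y$ is large and $D<y^{1/(25k)}$. We apply Theorem \ref{indep} to $\cF(y)$ with $r=26k$, so that $y^{13/r}=y^{1/(2k)}$. Let $f$ be one of the forms being counted. If no conjugate of $f$ belonged to $\cE$, its orbit would be independent up to $2y^{1/(2k)}$, and Proposition \ref{key} would give
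$$(y/2)^{1/2}\le 4D\,\bigl(2y^{1/(2k)}\bigr)^{k-1}\le 2^{k+1}y^{\frac12-\frac1{2k}+\frac1{25k}}.$$
This is false for large $y$. So the orbit of $f$ meets $\cE$. Since each such orbit has at most $D$ elements, the number of forms being counted is at most
$$D|\cE|\le D(D\log x)^{52k}.$$
Adding over the $O(\log x)$ values $y=x,x/2,x/4,\dots$ we get $O((D\log x)^{52k+1})$ forms in all. This proves Theorem \ref{odd}.

Now take $D=x^{1/(100k)}$. The theorem leaves
$$O\bigl(x^{53/100}(\log x)^{53k}\bigr)=O(x^{3/5})$$
forms with $Q\le x$ and $d(f)\le x^{1/(100k)}$. They occupy at most that many levels, which gives part (b) of Corollary \ref{power}. Part (a) is the case $x=Q$.

\medskip
\noindent{\bf Remark:} One can also let $N$ run over all multiples of the conductor $M_0$ of $\chi$. Write $N=MQ$, where $Q$ is the product of the primes that divide $N$ exactly once and do not divide $M_0$. The sum of $1/M$ over the possible values of $M$ converges, so the levels with $M>B$ have upper density tending to $0$ as $B\to\infty$. Applying Theorem \ref{odd} to each $M\le B$, we see that outside a set of levels of density zero, every newform of weight $k$, level $N$ and nebentypus $\chi$ has $d(f)>N^{1/(100k)}$.

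\section{Theorem \ref{even} via the method of Ash and Stevens}

In this section $M=1$, $K$ is even and $p>K+1$. We fix a prime $\mathfrak P$ above $p$ in the ring of all algebraic integers, with residue field $\overline\F_p$. The next lemma shows that there are fewer systems of eigenvalues modulo $\mathfrak P$ than newforms. It is a standard consequence of the method of \cite{AS}. Much finer information on the resulting congruences can be found in \cite{CG}.

\begin{lem}\label{systems}
As $f$ runs over the newforms of level $p$, trivial nebentypus and weight at most $K$, the sequence $(b_\ell(f)\bmod\mathfrak P)_{\ell\ne p}$ takes at most $Kp/24+O(1)$ values.
\end{lem}

\pf Let $\Gamma=\SL_2(\Z)$ and $G=\GL_2(\F_p)$, let $B\subset G$ be the Borel subgroup, and put $V_n=\Sym^n\overline\F_p^{\,2}$. For a finite dimensional $\overline\F_p[G]$-module $W$, the operators $T_\ell$, $\ell\neq p$, act on $H^1(\Gamma,W)$, and twisting $W$ by $\det$ multiplies $T_\ell$ by $\ell$. By the long exact sequence, a system of eigenvalues that occurs for $W$ also occurs for one of its composition factors.

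Let $f$ have weight $k=2j+2$. By the Eichler--Shimura isomorphism, the reduction of $(a_\ell(f))$ occurs in $H^1(\Gamma_0(p),V_{2j})$. By Shapiro's lemma, the reduction of
$$\ell^{-j}a_\ell(f)=\ell^{1-K/2}b_\ell(f)$$
therefore occurs in $H^1(\Gamma,\Ind_B^G(V_{2j}\otimes\det^{-j}))$. The composition factors of $V_{2j}\otimes\det^{-j}$ as a $B$-module are the characters $\alpha^{\pm i}$, $0\le i\le j$, where $\alpha$ is the quotient of the diagonal entries. The module $\Ind_B^G\alpha^{\pm i}$ has the two composition factors
\begin{equation}\label{factors}
V_{2i}\otimes{\det}^{-i}\qquad\text{and}\qquad V_{p-1-2i}\otimes{\det}^{i}
\end{equation}
(cf.\ \cite{AS}, Section 3). Hence all our systems, after the common twist by $\ell^{1-K/2}$, occur for one of the modules (\ref{factors}) with $0\le i<K/2$.

It remains to see that at most $n/12+2$ systems occur in $H^1(\Gamma,V_n)$ when $0\le n\le p-1$. For $n=0$ the group vanishes. For $n>0$ let $L=\Sym^n\Z_p^2$. Since $p\ge5$ we have $H^2(\Gamma,L)=0$, so $H^1(\Gamma,V_n)=H^1(\Gamma,L)\otimes\overline\F_p$. Moreover $H^1(\Gamma,L)$ is torsion free, because $H^0(\Gamma,V_n)=0$. Thus every system lifts to characteristic zero, where it comes from an eigenform in $M_{n+2}(\Gamma)$. This space has dimension at most $n/12+2$. Adding over (\ref{factors}) we obtain $(K/2)(p/12)+O(1)$.\epf

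To prove Theorem \ref{even}, let $p$ be large and put $\delta=\log p/(250K\log\log p)$. We apply Theorem \ref{indep} with
$$x=p,\qquad D=\lfloor\log p\rfloor,\qquad r=\Bigl\lfloor\frac{\log p}{8\log\log p}\Bigr\rfloor .$$
Then $|\cE|\le(\log p)^{4r}\le p^{1/2}$, and $2p^{13/r}\le Y:=(\log p)^{105}<p$. Among the newforms of level $p$, trivial nebentypus and weight at most $K$ with $d(f)\le\delta$, we discard those having a conjugate in $\cE$. This removes at most $\delta p^{1/2}=o(p)$ forms.

Suppose that two different remaining forms $f$ and $g$ satisfy $b_\ell(f)\equiv b_\ell(g)\pmod{\mathfrak P}$ for all $\ell\ne p$. The union $S$ of their orbits has $m\le2\delta\le D$ elements and avoids $\cE$, so it is independent up to $Y$. The determinant $\Delta$ of Lemma \ref{upper} has two rows that are congruent modulo $\mathfrak P$. Hence $p$ divides the non-zero integer $\Delta^2$, and
$$p\le(4mY^{K-1})^m\le Y^{Km}\le Y^{2K\delta}=p^{210/250},$$
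which is absurd. So the remaining forms have pairwise different reductions, and Lemma \ref{systems} completes the proof of Theorem \ref{even}.

\section{Large values of sums over primes}

We now prepare the proof of Theorem \ref{indep}. For $f\in\cF(x)$ let $\pi_f$ be the unitary cuspidal automorphic representation of $\GL_2$ over $\Q$ with $L(s,\pi_f)=\sum\lambda_f(n)n^{-s}$. It is tempered at every place. At the primes dividing $Q$ it is an unramified twist of the Steinberg representation. Since $Q>1$, it is not dihedral, that is, it has no non-trivial self-twist.

We will use the following results, in which $\pi,\pi'$ are non-dihedral cuspidal representations of $\GL_2$.

\begin{itemize}
\item[(A)] The adjoint lift $\Ad\pi$ is a cuspidal representation of $\GL_3$ (cf.\ \cite{GJ}). If $\Ad\pi\cong\Ad\pi'$, then $\pi'$ is a twist of $\pi$ by a character (\cite{Ra}, Theorem 4.1.2).
\item[(B)] If $\pi'$ is not a twist of $\pi$, the tensor product $\pi\boxtimes\pi'$ is a cuspidal representation of $\GL_4$ (\cite{Ra}, Theorem M). This lift and the one in (A) are compatible with the local Langlands correspondence at all places.
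\item[(C)] The constituents of an isobaric sum of cuspidal representations are determined by its Satake parameters at almost all primes (cf.\ \cite{JS}).
\item[(D)] Let $\Pi\not\cong\Pi'$ be tempered cuspidal representations of $\GL_m$ and $\GL_{m'}$, where $m,m'\le4$, with central characters of finite order and conductors $q,q'$. The Rankin--Selberg function $L(s,\Pi\times\widetilde\Pi')$ is entire, and its local roots have absolute value at most $1$. Its conductor is at most $(qq')^4$ (cf.\ \cite{BH}). If the archimedean components lie in a fixed finite set, the convexity bound gives
$$L(\tfrac12+\varepsilon+it,\Pi\times\widetilde\Pi')\ll_\varepsilon qq'(1+|t|)^{4}$$
for $0<\varepsilon<1/2$ (cf.\ \cite{IK}, Sections 5.2 and 5.12).
\end{itemize}

\begin{lem}\label{twists}
If $f,g\in\cF(x)$ and $\pi_f\cong\pi_g\otimes\psi$, then $\psi$ is a Dirichlet character of conductor dividing $8M$.
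\end{lem}

\pf Comparing central characters, $\psi^2$ has finite order and conductor dividing $M$. At a prime $p\nmid M$, both local components are unramified principal series or unramified twists of Steinberg. A ramified twist of such a representation has conductor divisible by $p^2$, so $\psi$ is unramified at $p$. At a prime $p\mid M$, every element of $1+8M\Z_p$ is the square of an element of $1+M\Z_p$, so $\psi$ is trivial on it.\epf

To a pair $f,g\in\cF(x)$ of the same level $MQ$, possibly with $f=g$, we attach the representation
$$\Pi(f,g)=\begin{cases}
\Ad\pi_g\otimes\psi&\text{if }\pi_f\cong\pi_g\otimes\psi,\\
\pi_f\boxtimes\widetilde\pi_g&\text{if $\pi_f$ is not a twist of $\pi_g$.}
\end{cases}$$
It is cuspidal by (A) and (B), since $\widetilde\pi_g$ is a twist of $\pi_g$. In the first case $\psi$ is unique, and it is trivial exactly when $f=g$. Let $\lambda_\Pi(n)$ be the Dirichlet coefficients of $L(s,\Pi)$. For $\Pi=\Pi(f,g)$ and $\ell\nmid MQ$ we have
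\begin{equation}\label{product}
\lambda_f(\ell)\overline{\lambda_g(\ell)}=\begin{cases}\lambda_\Pi(\ell)+\psi(\ell)&\text{in the first case,}\\ \lambda_\Pi(\ell)&\text{in the second.}\end{cases}
\end{equation}

Let $\cA$ be the set of isomorphism classes obtained in this way. Every $\Pi\in\cA$ is tempered, so $|\lambda_\Pi(\ell)|\le4$ for all $\ell$. Its central character has finite order, and its archimedean component lies in a finite set depending only on $K$. Its conductor is $O(x^2)$. Indeed, the exponent of the conductor is bounded at the primes dividing $M$, and it equals $2$ at the primes dividing $Q$, where inertia acts unipotently with one Jordan block of size $3$ and at most one of size $1$.

\begin{lem}\label{fibres}
Each $\Pi\in\cA$ comes from $O(1)$ pairs $(f,g)$.
\end{lem}

\pf By (A) and Lemma \ref{twists}, only $O(1)$ forms of $\cF(x)$ have a given adjoint lift. So it is enough to show that $\Pi$ leaves $O(1)$ possibilities for $\Ad\pi_f$ and $\Ad\pi_g$. In the first case both are equal to $\Pi\otimes\psi^{-1}$, and there are $O(1)$ choices of $\psi$. In the second case we use the identity
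$$\textstyle\bigwedge^2(U\otimes V)\cong(\Ad U\oplus\Ad V)\otimes\det U\otimes\det V$$
for two-dimensional representations $U,V$. It shows that $\Pi$ and the two nebentypus characters determine the Satake parameters of $\Ad\pi_f\boxplus\Ad\pi_g$ at almost all primes. There are $O(1)$ choices for these characters, and we conclude by (C).\epf

\begin{lem}\label{RS}
Let $\Pi,\Pi'\in\cA$, $Z\ge2$ and $0<\varepsilon<1/2$. Then
$$\sum_{n\ge1}\mu^2(n)\lambda_\Pi(n)\overline{\lambda_{\Pi'}(n)}\,e^{-n/Z}\ll_\varepsilon
\begin{cases}Z(\log Z)^{15}&\text{if }\Pi=\Pi',\\ Z^{1/2+\varepsilon}x^{4+\varepsilon}&\text{if }\Pi\ne\Pi'.\end{cases}$$
\end{lem}

\pf The first bound follows from $\mu^2(n)|\lambda_\Pi(n)|^2\le\tau_{16}(n)$. For the second, write
$$F(s)=\prod_\ell\Bigl(1+\lambda_\Pi(\ell)\overline{\lambda_{\Pi'}(\ell)}\,\ell^{-s}\Bigr)=L(s,\Pi\times\widetilde\Pi')H(s).$$
The Euler factors of $H$ are polynomials in $\ell^{-s}$ with bounded degree and coefficients. They are $1+O(\ell^{-2\Re s})$ when $\Pi$ and $\Pi'$ are unramified at $\ell$. So $H$ is holomorphic and $O_\varepsilon(x^\varepsilon)$ in $\Re s\ge1/2+\varepsilon$. Our sum is
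$$\frac1{2\pi i}\int_{\Re s=2}F(s)\Gamma(s)Z^s\,ds.$$
We move the contour to $\Re s=1/2+\varepsilon$ and apply (D) with $qq'\ll x^4$.\epf

Lemma \ref{RS} is useful only for long sums. The following elementary fact lets us pass from a short sum over primes to a long sum over square-free integers.

\begin{lem}\label{symmetric}
Let $z_1,\dots,z_P$ be complex numbers with $|z_i|\le4$, let $s$ be their sum, and let $e_r$ be their $r$-th elementary symmetric function, $r\geq1$. If $|s|^2\ge200r^3P$, then
$$|e_r|\ge\frac{|s|^r}{2\,r!}.$$
\end{lem}

\pf On the circle $|t|=r/|s|$ we have $|tz_i|\le1/2$. Since $|\log(1+u)-u|\le|u|^2$ for $|u|\le1/2$, we get
$$\prod_i(1+tz_i)=e^{st+\eta(t)},\qquad|\eta(t)|\le\frac{16Pr^2}{|s|^2}\le\frac2{25r}.$$
In particular $|e^{\eta(t)}-1|\le4/(25r)$. Cauchy's estimate for the coefficient of $t^r$, together with $r!\le3r(r/e)^r$, gives
$$\Bigl|e_r-\frac{s^r}{r!}\Bigr|\le\Bigl(\frac{|s|}{r}\Bigr)^re^r\,\frac4{25r}\le\frac{12}{25}\,\frac{|s|^r}{r!},$$
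and the lemma follows.\epf

We can now prove the main result of this section.

\begin{prop}\label{large}
Fix $c>0$, and let $x$ be sufficiently large in terms of $c$, $K$ and $M$. Let $D,r$ be positive integers, put $X=x^{13/r}$, and assume that
\begin{equation}\label{range}
X\ge(D\log x)^{12}.
\end{equation}
Let $\cP$ be a set of $P\ge cX/\log X$ primes in $(X,2X]$. Then the number $R$ of representations $\Pi\in\cA$ with
\begin{equation}\label{big}
\Bigl|\sum_{\ell\in\cP}\lambda_\Pi(\ell)\Bigr|\ge\frac P{2D}
\end{equation}
satisfies $R\le(CD^2\log x)^r(\log x)^{15}$, where $C$ depends only on $c$, $K$ and $M$.
\end{prop}

\pf From (\ref{range}) we get, for large $x$,
\begin{equation}\label{sizes}
(D\log x)^{2r}\le x^{13/6},\qquad r\le\frac{2\log x}{\log\log x},\qquad P\ge X^{1/2}\ge800D^2r^3.
\end{equation}
Let $\cN$ be the set of products of $r$ distinct primes of $\cP$. It has at most $P^r/r!$ elements, none of them larger than
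$$Z=(2X)^r=2^rx^{13}=x^{13+o(1)}.$$
Let $\Pi_1,\dots,\Pi_R$ be the representations satisfying (\ref{big}). By the last inequality in (\ref{sizes}), Lemma \ref{symmetric} applies to each of them and gives
\begin{equation}\label{amplified}
\Bigl|\sum_{n\in\cN}\lambda_{\Pi_i}(n)\Bigr|\ge\frac1{2\,r!}\Bigl(\frac P{2D}\Bigr)^r.
\end{equation}

In the space of square summable sequences consider the vectors
$$u_i(n)=\mu^2(n)\lambda_{\Pi_i}(n)e^{-n/(2Z)},\qquad v(n)={\bf 1}_{\cN}(n)\,e^{n/(2Z)}.$$
The sum in (\ref{amplified}) is $\langle u_i,v\rangle$, and $\|v\|^2\le eP^r/r!$. The norm of a Hermitian matrix is at most its largest absolute row sum. Applying this to the Gram matrix of the $u_i$, and then using Lemma \ref{RS} with a small $\varepsilon$, we find
\begin{align*}
\sum_{i}|\langle u_i,v\rangle|^2&\le\|v\|^2\max_i\sum_j|\langle u_i,u_j\rangle|\\
&\ll\frac{P^r}{r!}\Bigl(2^rx^{13}(\log x)^{15}+Rx^{53/5}\Bigr).
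\end{align*}
Comparison with (\ref{amplified}) gives
$$R\ll(4D^2)^r\,\frac{r!}{P^r}\Bigl(2^rx^{13}(\log x)^{15}+Rx^{53/5}\Bigr).$$
Since $r\log X=13\log x$, we have $r!/P^r\le(r/P)^r\le(13c^{-1}\log x)^rx^{-13}$. Therefore
$$R\ll\bigl(104c^{-1}D^2\log x\bigr)^r\Bigl((\log x)^{15}+Rx^{-12/5}\Bigr),$$
with an implied constant independent of $r$ and $D$. For large $x$ the first factor is at most $(D\log x)^{2r}\le x^{13/6}$. As $13/6<12/5$, the term containing $R$ can be absorbed in the left hand side, and the proposition follows.\epf

\section{Proof of Theorem \ref{indep}}

If $(D\log x)^{2r}>x^{13/6}$ we can take $\cE=\cF(x)$, because $|\cF(x)|\ll x^2$. So we assume the opposite inequality, which is (\ref{range}) with $X=x^{13/r}$. In particular $X$ is large. By the Prime Number Theorem in arithmetic progressions, we can choose a set $\cP$ of $P\gg X/\log X$ primes in $(X,2X]$ with exactly the same number of elements in each reduced class modulo $8M$. Then
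\begin{equation}\label{balanced}
\sum_{\ell\in\cP}\psi(\ell)=0
\end{equation}
for every non-trivial character $\psi$ of conductor dividing $8M$.

We define $\cE$ as the set of forms that belong to some pair $(f,g)$ for which $\Pi(f,g)$ satisfies (\ref{big}). By Lemma \ref{fibres} and Proposition \ref{large},
$$|\cE|\ll(CD^2\log x)^r(\log x)^{15}\le(D\log x)^{2r}\bigl(C(\log x)^{-1/4}\bigr)^r,$$
where we have used $r\ge20$. Hence $|\cE|\le(D\log x)^{2r}$ for large $x$.

Let $f_1,\dots,f_m$, with $m\le D$, be distinct forms of level $MQ$ in $\cF(x)\setminus\cE$, and consider the Gram matrix
$$G_{ij}=\sum_{\ell\in\cP}\lambda_{f_i}(\ell)\overline{\lambda_{f_j}(\ell)}.$$
We evaluate it with (\ref{product}). By Lemma \ref{twists} and (\ref{balanced}), the character $\psi$, when it is present, contributes $P$ if $i=j$ and $0$ otherwise. At most $\log x/\log X\le r$ primes of $\cP$ divide $MQ$, and at each of them the two sides of (\ref{product}) differ by at most $9$. Therefore
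$$|G_{ij}-P\delta_{ij}|\le\Bigl|\sum_{\ell\in\cP}\lambda_{\Pi(f_i,f_j)}(\ell)\Bigr|+9r<\frac P{2D}+9r\le\frac PD,$$
by the definition of $\cE$ and by (\ref{sizes}). Every absolute row sum of $P^{-1}G-I$ is thus smaller than $1$, and $G$ is invertible. So the vectors $(\lambda_{f_i}(\ell))_{\ell\in\cP}$ are linearly independent, and the set $\{f_1,\dots,f_m\}$ is independent up to $2X$. This completes the proof of Theorem \ref{indep}, and with it the proofs of Theorems \ref{odd} and \ref{even}.

\medskip
\noindent{\bf Remark:} Assume the Riemann Hypothesis for $L(s,\Pi\otimes\psi)$, for all $\Pi\in\cA$ and all characters $\psi$ modulo $8M$. Let $f\in\cF(Q)$ have odd weight $k$ and level $MQ$, with $Q$ large and $D=d(f)\le Q$. Take $X=D^2(\log Q)^7$, and form $\cP$ with the first primes after $X$ in each class. By Theorem 5.15 of \cite{IK} and partial summation, the sums in (\ref{big}) are $O(X^{1/2}(\log Q)^2)=o(P/D)$. The primes dividing $Q$ contribute $O(\log Q)$ to $G_{ij}$. The argument above then shows that the orbit of $f$ is independent up to $2X$, and Proposition \ref{key} gives, for every such $f$,
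$$[\Q_f:\Q]\gg Q^{1/(4k-2)}(\log Q)^{-4}.$$

\end{document}
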